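\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}

\title{\MakeUppercase{Size-Ramsey Numbers of Minor-Free Graphs (and Beyond)}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For fixed $t$, $\Delta$ and $k$, we prove that every $n$-vertex $K_t$-minor-free graph of maximum degree $\Delta$ has $k$-colour size-Ramsey number $O(n)$. The best published bound was $n^{3/2-1/(2\Delta)}$, up to logarithmic factors. In fact, a single graph with $O(n)$ vertices and bounded degree has, in every $k$-colouring of its edges, a colour class containing all of these graphs. The same holds for bounded-degree graphs that exclude an induced minor or a fat minor. The proof includes a substitute for the circle packing theorem: all of these graphs admit regular maps into a hyperbolic space of fixed dimension.
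\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{$k$-colour size-Ramsey number} $\hat r_k(G)$ of a graph $G$ is the least number of edges in a graph $H$ such that every $k$-colouring of $E(H)$ contains a monochromatic copy of $G$. We determine its order of growth for bounded-degree graphs in every proper minor-closed class.

\begin{thm}\label{main}
For all $t,\Delta,k$ there exists $C$ such that every $n$-vertex $K_t$-minor-free graph $G$ of maximum degree at most $\Delta$ satisfies $\hat r_k(G)\le Cn$.
\end{thm}

Since $\hat r_k(G)\ge |E(G)|$, only the constant can be improved. The degree bound cannot be dropped, because double stars have quadratic size-Ramsey number \cite{EFRS}.

\subsection{Previous Work}

Size-Ramsey numbers were introduced by Erd\H{o}s, Faudree, Rousseau, and Schelp \cite{EFRS}. Linear bounds were proved for paths by Beck \cite{Beck}, for bounded-degree trees by Friedman and Pippenger \cite{FP}, and for graphs of bounded degree and bounded treewidth by Kam\v{c}ev, Liebenau, Wood, and Yepremyan \cite{KLWY} and Berger et al.\ \cite{Berger}.

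Bounded degree alone is not enough. R\"odl and Szemer\'edi \cite{RS} found superlinear examples, and Tikhomirov \cite{Tik} raised their lower bound to $n\exp(\Omega(\sqrt{\log n}))$. In the other direction, Campos, Dahia, Marciano, and Mota \cite{CDMM} recently proved the general bound $n^{2-2/\Delta+O(\Delta^{-2})}$.

Minor-closed classes lie between these two settings. Prompted by a question in \cite{KLWY}, Dragani\'c, Kaufmann, Munh\'a Correia, Petrova, and Steiner \cite{DKMPS} proved the bound $n^{3/2-1/(2\Delta)}(\log n)^{O(1)}$ for the graphs in Theorem~\ref{main}. This is the closest earlier result. It builds on the $O(n^{5/4})$ bound of Conlon, Nenadov, and Truji\'c \cite{CNT} for the grid. Both proofs blow up a bounded-degree graph by a factor of about $\sqrt n$, which forces a polynomial loss.

Without colours, such a loss is known to be avoidable. Dujmovi\'c, Esperet, Gavoille, Joret, Micek, and Morin \cite{DEGJMM} gave an adjacency labelling scheme that yields an $n^{1+o(1)}$-vertex induced-universal graph for these classes. The degree bound was later removed \cite{DGJMMW}.

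\subsection{New Results}

An \emph{$\ell$-fat $K_t$ minor} \cite{GP} consists of connected subgraphs $B_1,\dots,B_t$ and, for all $i<j$, a path $P_{ij}$ from $B_i$ to $B_j$. Any two of these subgraphs and paths must be at distance at least $\ell$, except for the pairs $P_{ij},B_i$ and $P_{ij},B_j$. A $1$-fat $K_t$ minor gives a $K_t$ minor, and a $2$-fat one gives every $t$-vertex graph as an induced minor. Theorem~\ref{main} is therefore a special case of the following.

\begin{thm}\label{main-all}
For all $t,\ell,\Delta,k$ there exists $C$ such that, for every $n$, some graph $H$ with at most $Cn$ vertices and maximum degree at most $C$ has the following property. In every $k$-colouring of $E(H)$, one colour class contains every $n$-vertex graph with maximum degree at most $\Delta$ and no $\ell$-fat $K_t$ minor. Such hosts exist, in particular, for the bounded-degree members of
\begin{enumerate}
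\item any proper minor-closed class; and
\item any class that excludes an induced minor, such as string graphs.
\end{enumerate}
\end{thm}

Hunter and Sudakov \cite{HS} showed that a bounded-degree Ramsey host for a bounded-degree graph can be converted, by a blow-up of constant size, into a host in which the monochromatic copy is induced. Hence the \emph{induced} size-Ramsey numbers of all these graphs are linear too.

The proof resembles that of \cite{DEGJMM}, from which we take the idea of short transition codes. There the graph is cut into rows, and a vertex is addressed by a position in a tree. The tree changes so little from one row to the next that the addresses of adjacent vertices differ by a short transition code, and rebalancing keeps the losses from accumulating. Our addresses are positions in a constant number of trees, and our transition codes have constant length: they are the edges of the host. A colouring now forbids most transitions, so the quantity that must be rebalanced is the number of choices still available. We do this with a topological operation, in place of the bulk trees of \cite{DEGJMM}.

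The rows also have a different source. A \emph{$(d,K)$-layout} of $G$ gives each vertex $v$ a \emph{centre} $z_v\in\R^d$ and a \emph{radius} $r_v>0$ such that
\begin{enumerate}
\item[(L1)] if $u$ is adjacent to $v$, then $r_u\le Kr_v$ and $\|z_u-z_v\|_\infty\le Kr_v$; and
\item[(L2)] for all $z\in\R^d$ and $r>0$, at most $K$ vertices $v$ have $r\le r_v\le 2r$ and $\|z_v-z\|_\infty\le r$.
\end{enumerate}
In the terminology of \cite{BST}, this is a regular map into $(d+1)$-dimensional hyperbolic space. A row will consist of vertices with comparable radii. For bounded-degree planar graphs, circle packing supplies a layout. We show that planarity is not needed.

\begin{thm}\label{layout}
For all $t,\ell,\Delta$ there exists $K$ such that every graph with maximum degree at most $\Delta$ and no $\ell$-fat $K_t$ minor has a $(200,K)$-layout.
\end{thm}

The proof does not use the graph minor structure theorem. It starts from the duality between flows and vertex weights of Biswal, Lee, and Rao \cite{BLR}, developed further in \cite{KLPT,Lee}; flows were used for induced minors in \cite{KoL}. Our addition is a fixed-point argument that controls all scales at once. The proof ends with a multiscale version of the embedding of Krauthgamer and Lee \cite{KL}.

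\subsection{Outline}

Section~\ref{prelim} collects definitions and known tools. Section~\ref{scripts} gives rules for growing trees that can be followed inside any dense part of the host. Section~\ref{rows} uses these rules to treat graphs that come with a layout. Section~\ref{fat} proves Theorem~\ref{layout}, and Section~\ref{conclusion} lists open problems.

\section{Preliminaries}\label{prelim}

\subsection{Layouts}

Layouts restrict to subgraphs. They are preserved by translating the centres, and by scaling centres and radii together. A graph with a $(d,K)$-layout has maximum degree bounded in terms of $d$ and $K$. We always take $K$ to be a positive integer.

\begin{lem}\label{connect}
If each component of an $n$-vertex graph $G$ has a $(d,K)$-layout, then $G$ is a subgraph of a connected graph with at most $(K+2)n$ vertices and a $(d,K+5)$-layout.
\end{lem}

\begin{proof}
Let the $i$th component have $n_i$ vertices, and let $v_i$ have the largest radius among them. Give $v_i$ radius $2^{-n_i-K}$ and centre $(5i,0,\dots,0)$ by scaling and translating. All centres of the component are then within distance $1$ of $z_{v_i}$. Attach to $v_i$ a path of $n_i+K$ new vertices, all centred at $z_{v_i}$, whose radii double until they reach $1$. Join the far ends of consecutive paths.
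\end{proof}

\subsection{Products of Trees and Commuting Expanders}

Let $S_1,\dots,S_m$ be trees, each with a proper $\{0,1\}$-colouring called \emph{parity}. Their vertices are \emph{nodes}, and the elements of $\prod_i V(S_i)$ are \emph{points}. Two points are \emph{$i$-adjacent} if their $i$th coordinates are adjacent and their other coordinates agree.

A \emph{box} is a product $Q=Q_1\times\dots\times Q_m$ of subtrees, each with at least one edge. Its \emph{excess} is $\sum_i(|E(Q_i)|-1)$. A \emph{cube} is a box of excess $0$, and its points are its \emph{corners}. Parity identifies every cube with $\{0,1\}^m$. Isomorphisms of boxes act factor by factor and preserve parity.

A \emph{$\lambda$-system with $m$ directions} is a finite group $\Gamma$ with subsets $A_1,\dots,A_m$ such that
\begin{itemize}
\item $A_i=A_i^{-1}$, $A_iA_j=A_jA_i$, and $|A_1\cdots A_m|=\prod_i|A_i|$; and
\item $|A_i|\ge1/\lambda$, and the normalized adjacency operator of the Cayley graph of $A_i$ has norm at most $\lambda$ on functions with sum zero.
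\end{itemize}
We write $A_I:=\prod_{i\in I}A_i$. These objects go back to Jordan and Livn\'e \cite{JL}.

\begin{thm}[\cite{LPS}, {\cite[Section 4.2]{HLMRZ}}]\label{lps}
For all $D$ and $\lambda>0$ there exists $C$ such that, for every $N\ge1$, there is a $\lambda$-system with $D$ directions, $N\le|\Gamma|\le CN$, and $|A_i|\le C$ for all $i$.
\end{thm}

Explicitly, fix large distinct primes $p_1,\dots,p_D\equiv1\pmod 4$, and take a large prime $q\equiv1\pmod{4p_1\cdots p_D}$. Let $A_i$ consist of the $p_i+1$ Lubotzky--Phillips--Sarnak generators of $\Gamma=\mathrm{PSL}_2(\mathbb F_q)$. The prime number theorem for progressions provides $q$ of the required size.

A \emph{realization} of a product of subtrees is a map $\varphi$ from its points to $\Gamma$ such that $\varphi(p')\in\varphi(p)A_i$ whenever $p$ and $p'$ are $i$-adjacent.

\begin{lem}\label{extension}
\begin{enumerate}
\item[(i)] For opposite corners $p,p'$ of a cube, any values with $\varphi(p')\in\varphi(p)A_1\cdots A_m$ extend uniquely to a realization.
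\item[(ii)] In a product of subtrees, any realizations of the $m$ axes through a point $p$ that agree at $p$ extend uniquely to a realization.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), assume $\varphi(p)=1$. For each set $I$ of directions, $\varphi(p')$ is uniquely a product $g_Ig'$ with $g_I\in A_I$ and $g'\in A_{I^c}$. The corner that differs from $p$ in the directions $I$ must receive $g_I$, and this is a realization.

By symmetry of the $A_i$ and unique factorization, three corners of a square determine the fourth. So the axes determine a realization of a cube, and by counting with (i), every choice of axes occurs.

For a general product, treat the points in order of distance from $p$. A point that differs from $p$ in $c\ge2$ coordinates is the far corner of a unique $c$-dimensional cube whose other corners are nearer to $p$. Apply the cube case at its near corner. Uniqueness gives agreement with the earlier values.
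\end{proof}

We use two consequences throughout. A uniformly random realization restricts to a uniformly random realization of any subproduct. Also, if a new leaf $y'$ is attached to a node $x$ of the $i$th factor, then every realization has exactly $|A_i|$ extensions. For any point $p$ with $p_i=x$, these correspond bijectively to the possible values in $\varphi(p)A_i$ at the new neighbour of $p$.

\subsection{Two Ramsey Facts}

\begin{thm}[Graham and Rothschild \cite{GR}]\label{gr}
For all $k,m$ there exists $D$ with the following property. For every $k$-colouring of the pairs of $\{0,1\}^D$, there is an injection $\iota:\{0,1\}^m\to\{0,1\}^D$ whose image is monochromatic and each of whose coordinates is one of the functions $0$, $1$, $x_j$, $1-x_j$.
\end{thm}

The \emph{$N$-blow-up} of a graph replaces each vertex by an independent set of size $N$ and each edge by a complete bipartite graph. The next lemma is standard; compare \cite[Lemma 2.3]{CNT}.

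\begin{lem}\label{blowup}
For all $k,\Delta,L$ there exists $N$ with the following property. In every $k$-edge-colouring of the $N$-blow-up of a graph of maximum degree at most $\Delta$, one can keep $L$ vertices from each class so that each of the complete bipartite graphs becomes monochromatic.
\end{lem}

\begin{proof}
Partition the edges into $\Delta+1$ matchings. For each matching in turn, shrink the classes using the bipartite Ramsey theorem.
\end{proof}

\subsection{Cell Complexes}

A \emph{complex} is a finite regular CW complex $W$. Cells are closed, a cell is a face of itself, and $|W|$ is the number of cells. Through the barycentric subdivision, each $q\in W$ has non-negative coordinates $(q_\tau)_\tau$ that sum to $1$ and are supported on a chain of nested cells. We measure distance by the supremum norm of these coordinates. Euclidean cubes also carry the supremum norm.

\begin{lem}\label{filling}
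For all $c,N,\Lambda$ there exists $\Lambda'$ with the following property. Let $W$ be a $(c-1)$-connected complex with $|W|\le N$. Every continuous map $f:\partial[0,1]^c\to W$ that is $\Lambda$-Lipschitz on each facet has a $\Lambda'$-Lipschitz extension to $[0,1]^c$.
\end{lem}

\begin{proof}
There are finitely many $W$, and each is a Lipschitz retract of a neighbourhood in $\R^{|W|}$. A given $f$ has a continuous extension, and hence a Lipschitz one, by approximating and retracting. This extension also serves all maps uniformly close to $f$: interpolate linearly on a collar and retract. By the Arzel\`a--Ascoli theorem, finitely many $f$ suffice.
\end{proof}

\section{Scripts}\label{scripts}

A \emph{script} grows trees $S_1,\dots,S_m$, starting from single edges. As it runs, it \emph{certifies} some boxes with non-negative integer \emph{grades} and \emph{marks} some points. At the start, the only cube is certified with grade $0$ and its corners are marked. A certificate $(Q,s)$ also counts as a certificate $(Q',s')$ for every box $Q'\subseteq Q$ and every $s'\ge s$.

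A \emph{step of grade $s$} selects a certificate $(Q,s)$, a direction $i$, and a leaf $y$ of $Q_i$, with neighbour $x$ in $Q_i$. It attaches a new leaf $y'$, the \emph{twin} of $y$, to $x$ in $S_i$. Then:
\begin{enumerate}
\item[(S1)] For each certificate $(Q',s')$ with $Q'\subseteq Q$, the box obtained from $Q'$ by replacing $y$ with $y'$ is certified with grade $s'$.
\item[(S2)] For some chosen certificates $(Q',s')$ with $x\in Q'_i$, the box obtained by adding $y'$ to $Q'_i$ is certified with grade $\max\{s,s'\}+1$.
\item[(S3)] Some chosen points with $i$th coordinate $y'$ are marked. The \emph{parent} of each, obtained by replacing $y'$ with $x$, must already be marked.
\end{enumerate}
A script is \emph{$b$-bounded} if all grades and excesses it uses are at most $b$, each step makes at most $b$ choices in each of (S2) and (S3), and each point is the parent of at most $b$ marked points. There is no bound on the number of steps. This section proves the following lemma.

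\begin{lem}\label{realize}
For all $m,b$ and $\delta\in(0,1]$ there exists $\lambda>0$ with the following property. Take a $\lambda$-system with $m$ directions, a set $\Omega$ containing at least a $\delta$ fraction of the realizations of $\{0,1\}^m$, and a $b$-bounded script that marks at most $\lambda|\Gamma|$ points. Then the final product has a realization $\varphi$ such that
\begin{enumerate}
\item the restriction of $\varphi$ to each cube of grade $0$ belongs to $\Omega$; and
\item at most $L:=\max_i|A_i|$ marked points have the same image.
\end{enumerate}
\end{lem}

\subsection{Bad Realizations}

Consider the finitely many isomorphism types of boxes $Q$ of excess at most $b$. A \emph{condition} on $Q$ is a set of pairs $(Q',s')$, where $Q'\subseteq Q$ is a box and $0\le s'\le b$. Choose $\beta=\beta(m,b)$ to bound, for every $Q$, the number of sub-boxes, the number of ways to attach a leaf, and the number of pairs formed by a leaf and a condition. Put
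\[
\gamma_0:=\frac{\delta}{8\beta^2},\qquad \gamma_{s+1}:=\frac{\gamma_s^2}{8b\beta^2}.
\]

We build sets $B_s(Q)$ of realizations of $Q$, for $0\le s\le b$. Initially $B_0(\{0,1\}^m)$ is the complement of $\Omega$ and all the other sets are empty. A realization \emph{satisfies} a condition $\mathcal C$ if its restriction to $Q'$ lies outside $B_{s'}(Q')$ for every $(Q',s')\in\mathcal C$. Until nothing changes, add $\varphi$ to $B_s(Q)$, simultaneously for all $Q,s,\varphi$ to which one of the following rules applies.
\begin{enumerate}
\item[(R1)] For some condition $\mathcal C$ and some leaf $y$ of a factor $Q_i$, the realization $\varphi$ satisfies $\mathcal C$, but fewer than $\gamma_s|A_i|$ of the realizations that agree with $\varphi$ away from $y$ do so.
\item[(R2)] We have $s<b$ and, for some box $Q^+$ of excess at most $b$ obtained by attaching a leaf to $Q$, more than a $\gamma_s/(2b)$ fraction of the extensions of $\varphi$ lie in $B_{s+1}(Q^+)$.
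\item[(R3)] For some $Q'\subseteq Q$ and $s'\ge s$, the restriction of $\varphi$ to $Q'$ lies in $B_{s'}(Q')$.
\end{enumerate}
The final sets are invariant under isomorphisms.

\begin{lem}\label{survive}
Some realization of $\{0,1\}^m$ lies outside the final set $B_0(\{0,1\}^m)$.
\end{lem}

\begin{proof}
We show, by downward induction on $s$, that (R1) and (R2) together add at most a $2\beta\gamma_s$ fraction of the realizations of $Q$ to $B_s(Q)$.

Fix $y$, $\mathcal C$, and the values away from $y$. The set of completions that satisfy $\mathcal C$ only shrinks over time. It has fewer than $\gamma_s|A_i|$ members when (R1) first applies, and any later application concerns one of those members. Thus (R1) adds at most a $\beta\gamma_s$ fraction over the whole process.

Every member of $B_{s+1}(Q^+)$ has a restriction that was added by (R1) or (R2) at a grade at least $s+1$. By induction, $B_{s+1}(Q^+)$ has density at most $\beta\sum_{s'>s}2\beta\gamma_{s'}\le4\beta^2\gamma_{s+1}$. By Markov's inequality, (R2) adds a fraction at most $\beta(2b/\gamma_s)\cdot4\beta^2\gamma_{s+1}=\beta\gamma_s$. This completes the induction.

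A cube has no proper sub-box. Hence the members of $\Omega$ that enter $B_0(\{0,1\}^m)$ have density at most $\sum_s2\beta\gamma_s\le4\beta\gamma_0<\delta$.
\end{proof}

We follow the script, keeping $\varphi|_Q\notin B_s(Q)$ for every certificate $(Q,s)$. Lemma~\ref{survive} starts the process, and (R3) justifies passing to sub-boxes and larger grades. This invariant gives part~1 of Lemma~\ref{realize}.

Consider a step based on $(Q,s)$ in direction $i$. Let $\mathcal C$ consist of all certificates inside $Q$. Since (R1) does not apply, at least $\gamma_s|A_i|$ extensions to $y'$ respect all the certificates made by (S1). By (R3) and (R2), each certificate made by (S2) excludes at most $\gamma_s|A_i|/(2b)$ extensions. Therefore
\begin{equation}\label{choices}
\text{at least }\gamma_b|A_i|/2\text{ extensions preserve the invariant.}
\end{equation}

\subsection{Spreading the Marked Points}

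We use these choices to obtain part~2. The closure below is in the spirit of the pre-emptive embedding method of Gir\~ao and Hurley \cite{GH}. Put $\theta:=\gamma_b/(20mb^3)$ and $\lambda:=\theta/2^{m+1}$.

Let $U$ be the current set of images of marked points, and fix a direction $i$. In the Cayley graph of $A_i$, the expander mixing lemma shows that every set of at most $2\lambda|\Gamma|$ vertices induces average degree at most $3\lambda|A_i|\le\theta|A_i|$. Obtain $U_i$ from $U$ by repeatedly adding any vertex with more than $\theta|A_i|$ neighbours in the current set. After $|U|$ additions the average degree would exceed $\theta|A_i|$, so $|U_i|<2|U|$.

The set $U_i$ grows with $U$, and we keep it linearly ordered. Whenever it grows, we append the new vertices in an order in which each has at most $\theta|A_i|$ earlier new neighbours. The average degree bound makes this possible. Each new vertex also has at most $\theta|A_i|$ neighbours in the old set. So every vertex of $U_i$ has at most $2\theta|A_i|$ earlier neighbours.

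Call an arc $(g,h)$, with $g\in U_i$ and $h\in gA_i$, \emph{forward} if $h$ is later than $g$ or lies outside $U_i$. A forward arc stays forward. A point marked by a step in direction $i$ \emph{uses} the arc from the image of its parent to its own image. An arc of direction $i$ is \emph{full} once it has been used at least $L/|A_i|$ times.

We allow each step to use only forward arcs that are not full. Then each arc is used at most $L/|A_i|+b\le2bL/|A_i|$ times. The number of marked points with a given image is therefore at most
\[
2^m+\sum_{i=1}^m 2\theta|A_i|\cdot\frac{2bL}{|A_i|}\le5mb\theta L\le L.
\]
Each of these points is the parent of at most $b$ points, so at most $5mb^2\theta|A_i|$ arcs of direction $i$ leaving any $g\in U$ are full. At most $2\theta|A_i|+1\le3\theta|A_i|$ are not forward. The points marked in one step thus exclude at most $8mb^3\theta|A_i|<\gamma_b|A_i|/2$ extensions. By \eqref{choices}, an extension remains. This proves Lemma~\ref{realize}.

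\section{Graphs with a Layout}\label{rows}

We now turn a layout into a script. Hyperbolic space is known to embed in a product of binary trees \cite{BDS}. Here we need an embedding that can be grown with bounded grades.

\begin{lem}\label{address}
For all $d,K$ there exist $m,b$ with the following property. For every connected $n$-vertex graph $G$ with a $(d,K)$-layout, there is a $b$-bounded script with $m$ trees that marks at most $bn$ points, and each vertex $v$ can be given a marked point $p_v$, its \emph{address}, such that
\begin{enumerate}
\item the addresses of adjacent vertices are distinct corners of a cube of grade $0$; and
\item at most $b$ vertices share an address.
\end{enumerate}
\end{lem}

\subsection{Scaffolds and Rebalancing}

Rule (S2) raises grades. To keep them bounded, we attach boxes to the cells of a complex so that grade is controlled by dimension. At the end of each row we will return to the $d$-skeleton, which resets the grades.

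Put $f_0:=1$, $s_0:=0$, $f_{c+1}:=2f_c^2+1$ and $s_{c+1}:=s_c+f_c$. A \emph{scaffold} is a complex with a box $Q(\tau)$ for each cell $\tau$ such that
\begin{enumerate}
\item[(W1)] every factor of $Q(\tau)$ is a star, and $Q(\tau')\subseteq Q(\tau)$ whenever $\tau'\subseteq\tau$; and
\item[(W2)] a $c$-dimensional cell has at most $f_c$ faces, and its box has excess at most $s_c$ and is certified with grade $s_c$.
\end{enumerate}
In particular, the box of a vertex is a cube of grade $0$. We mark exactly the corners of these cubes. Every new vertex will get its cube from an existing vertex by (S1), so the parents required by (S3) are marked.

\begin{lem}\label{prism}
Let $Y$ be a subcomplex of a scaffold. Suppose that its boxes lie in a certified box $R$ whose $i$th factor is a single edge. Using $2|Y|+2$ steps in direction $i$, each of which adds its leaf to $R$ by (S2), we can attach $Y\times[0,4]$ along $Y=Y\times\{0\}$ to obtain a scaffold in which
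\begin{enumerate}
\item[(a)] all new boxes lie in the enlarged $R$;
\item[(b)] for each subcomplex $Y'\subseteq Y$, the set $Y'\times[0,4]$ is a subcomplex, and the cube of each of its vertices agrees outside direction $i$ with the cube of a vertex of $Y'$; and
\item[(c)] $Y\times\{4\}$ is a subcomplex, and the $i$th factor of each of its boxes consists of two new nodes.
\end{enumerate}
Each step applies (S2) to at most $|Y|$ boxes besides $R$. Its grade is at most the larger of $s_{\dim Y+1}$ and the current grade of $R$.
\end{lem}

\begin{proof}
Write $R_i=xy$. We first build $Y\times[0,1]$, treating the cells $\tau$ of $Y$ in order of dimension. For each $\tau$ we create one twin $y_\tau$ of $y$. The cell $\tau\times[0,1]$ will receive the box obtained from $Q(\tau)$ by adding $y_{\tau'}$ for all faces $\tau'$ of $\tau$. No box in $\tau\times\{1\}$ will contain $y$.

Suppose that the proper faces of $\tau$ have been treated. Then
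\[
D(\tau):=(\tau\times\{0\})\cup(\partial\tau\times[0,1])
\]
is already a subcomplex. Its boxes lie in the box $Q^-(\tau)$ obtained from $Q(\tau)$ by adding $y_{\tau'}$ for the proper faces $\tau'$. Create $y_\tau$ by a step based on $Q^-(\tau)$.

The balls $D(\tau)$ and $\tau\times\{1\}$ have the same boundary, so there is a homeomorphism between them that fixes this boundary. Use it to copy the cells of $D(\tau)$ onto $\tau\times\{1\}$. Copy their boxes too, replacing $y$ with $y_\tau$. This changes nothing on the common boundary, where $y$ does not occur. By (S1), the copied boxes keep their grades. Finally, make $\tau\times[0,1]$ a cell, with the box announced above. Property (W1) holds.

For (W2), let $c:=\dim\tau$. The complex $D(\tau)$ has at most $f_c^2$ cells, so the new cell has at most $f_{c+1}$ faces. Whenever a twin $y_{\tau'}$ is created, we apply (S2) to the current enlargement of $Q(\tau)$ for every $\tau\supseteq\tau'$. By induction on dimension, the steps for proper faces of $\tau$ have grade at most $s_c$. Hence $Q^-(\tau)$ is certified with grade $s_c+f_c-1$, and the box of $\tau\times[0,1]$ with grade $s_{c+1}$. The excess of the latter is also at most $s_{c+1}$.

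Next, create a twin $y'$ of $y$ by a step based on the current $R$. Let $Y\times[1,2]$ be the mirror image of $Y\times[0,1]$, with $y$ replaced by $y'$. The two halves agree on $Y\times\{1\}$, and (S1) again preserves grades.

Now $Y\times\{2\}$ is a copy of $Y$ with $i$th factor $y'x$. Repeat the construction with $(y',x)$ in place of $(x,y)$. Base the last step on the sub-box of $R$ whose $i$th factor is the star formed by $y'$ and its neighbours. It creates a twin $x'$ of $x$, and the boxes of $Y\times\{4\}$ have $i$th factor $y'x'$. Properties (a)--(c) follow from the construction.
\end{proof}

\subsection{The Rows}

Let $\rho\ge K+2$ be an integer, to be chosen in terms of $d$ and $K$. Give each vertex the \emph{depth} $h_v:=\log_\rho(1/r_v)-1$. Scale and translate the layout so that a vertex $v_0$ of least depth has depth $n$ and centre $(\frac12,\dots,\frac12)$.

Draw $G$ in $\R^d\times[0,\infty)$, with $v$ at $(z_v,h_v)$ and with straight edges. Add $n$ vertical segments of length $1$ that join $v_0$ to depth $0$. Call the resulting connected set $X$.

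\emph{Row $j$} is the slab $\R^d\times[j,j+1]$. Let $P_j$ consist of the closed $d$-cubes $\sigma$ of the grid $\rho^{-j}\mathbb Z^d$ for which $\sigma\times[j,\infty)$ meets $X$, together with their faces. For each such $d$-cube, $\sigma\times[j,j+1]$ is a \emph{tile}. The tiles cover $X$, and each $d$-cube of $P_{j+1}$ lies in one of $P_j$. Since $nK\rho^{-n-1}<\frac12$, the complex $P_0$ has just one $d$-cube.

Within row $j$ we multiply horizontal distances by $\rho^j$, so that tiles become unit cubes. By (L1), in the metric of any row that it meets, an edge of $G$ has length at most
\begin{equation}\label{short}
\max\{K/\rho,\ \log_\rho K\}.
\end{equation}
By (L2), each tile contains $O_{d,K,\rho}(1)$ vertices of $G$.

\begin{lem}\label{count}
$\sum_j|P_j|=O_{d,K}(n)$.
\end{lem}

\begin{proof}
Let $e_j$ be the number of segments of $X$ that meet row $j$. A segment meets at most three rows, so $\sum_je_j=O_{d,K}(n)$. Consider the part of $X$ at depth at least $j$. Each of its components reaches depth $j$, so there are at most $e_j$ components. In the metric of row $j$, their projections to $\R^d$ have total length at most $\sum_{i\ge j}e_i\rho^{j-i}$. A connected union of segments of total length $L$ meets $O_d(1+L)$ unit grid cubes. Thus $|P_j|=O_d(\sum_{i\ge j}e_i\rho^{j-i})$. Now sum over $j$.
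\end{proof}

\subsection{The Transition Between Rows}

We grow a scaffold $W$ of dimension at most $2d+1$, and a continuous map $F$ from the union of the tiles to $W$. Put $\eta:=1/(4d+4)$. At the start of row $j$ we require that
\begin{quote}
$F(\cdot,j)$ maps $P_j$ into the $d$-skeleton of $W$, and is $\eta$-Lipschitz on each face of $P_j$.
\end{quote}
For $j=0$, the scaffold is one vertex carrying the initial cube, and $F(\cdot,0)$ is constant. Each row is handled in three stages.

\paragraph{Localizing.}
Let $\sigma\in P_j$, and consider the cells $\tau$ with $F(z,j)_\tau>\eta$ for some $z\in\sigma$. There is at least one such cell. Each of them has a positive coordinate throughout $F(\sigma\times\{j\})$, so they form a chain. Let $\kappa(\sigma)$ be the largest. Then $\dim\kappa(\sigma)\le d$, and $\kappa(\sigma')\subseteq\kappa(\sigma)$ whenever $\sigma'\subseteq\sigma$.

Define $F(z,j+\frac12)$ by normalizing the coordinates $\max\{F(z,j)_\tau-\eta,0\}$, whose sum is at least $3/4$. Interpolate linearly between depths $j$ and $j+\frac12$. The result is $O_d(1)$-Lipschitz on each half-tile and maps $\sigma\times\{j+\frac12\}$ into $\kappa(\sigma)$.

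\paragraph{Growing the trees.}
For each $\sigma\in P_j$ we maintain a certified box $R(\sigma)$, initially $Q(\kappa(\sigma))$. Every leaf created while processing a face of $\sigma$ is added to $R(\sigma)$ by (S2). Process the faces of $P_j$ in order of dimension, and define
\begin{align*}
Y(\sigma)&:=\kappa(\sigma)\cup\bigcup_{\sigma'\subsetneq\sigma}Z(\sigma'),\qquad Z(\sigma):=Y(\sigma)\times[0,4],\\
M(\sigma)&:=\bigl(Y(\sigma)\times\{4\}\bigr)\cup\Bigl(\bigcup_{\sigma'\subsetneq\sigma}M(\sigma')\Bigr)\times[0,4]\ \subseteq Z(\sigma).
\end{align*}
Here $Z(\sigma)$ is attached using Lemma~\ref{prism}, with the box $R(\sigma)$ and the first direction in which $R(\sigma)$ is a single edge. The boxes of $Y(\sigma)$ lie in $R(\sigma)$, by Lemma~\ref{prism}(a) and because $R(\sigma')\subseteq R(\sigma)$.

We check that such a direction exists. A face of $P_j$ contains at most $3^d$ faces and lies in at most $3^d$ faces. Induction on $\dim\sigma$ therefore bounds $|Z(\sigma)|$, the number of steps spent on $\sigma$, and the excess and grade of $R(\sigma)$ by a function of $d$ alone. Let $m_0$ exceed this bound. Then one of the first $m_0$ directions is always available. We take $m:=m_0+\chi$, where $\chi=\chi(d,K)$ bounds the chromatic number of $G$.

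The same induction gives $\dim Z(\sigma)\le d+\dim\sigma+1\le 2d+1$. The complex $Y(\sigma)$ is obtained from the cell $\kappa(\sigma)$ by attaching cylinders one after another, so it is contractible. Hence so are $Z(\sigma)$ and $M(\sigma)$, which both deformation retract to $Y(\sigma)\times\{4\}$. Both $Z$ and $M$ are monotone under inclusion of faces.

\paragraph{Extending the map.}
Use Lemma~\ref{filling}, in order of dimension, to map each $\sigma\times\{j+1\}$ into the $d$-skeleton of $M(\sigma)$, which is $(d-1)$-connected. Then use it again to map each $\sigma\times[j+\frac12,j+1]$ into $Z(\sigma)$. The map $F$ is now $\Lambda$-Lipschitz on each tile of the row, where $\Lambda$ depends only on $d$. In particular, $\Lambda$ does not depend on $j$ or $\rho$. Choose $\rho$ so that
\begin{equation}\label{rho}
\Lambda\max\{K/\rho,\ \log_\rho K\}\le\eta.
\end{equation}
In the metric of row $j+1$, the map $F(\cdot,j+1)$ is $(\Lambda/\rho)$-Lipschitz on each face. So the requirement for the next row holds.

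\medskip
It remains to see that no point stays in use for long. Say that a subcomplex \emph{holds} a point if the point is a corner of the cube of one of its vertices.

\begin{lem}\label{local}
Each point is held by $Z(\sigma)$ for only $O_{d,\rho}(1)$ faces $\sigma$, over all rows.
\end{lem}

\begin{proof}
The \emph{origin} of a non-initial point is the face that was being processed when its youngest coordinate was created. Let $\sigma\in P_j$. Every node of $R(\sigma)$ either predates row $j$ or was created for a face of $\sigma$. By Lemma~\ref{prism}(a,b) and induction, a point held by $Z(\sigma)$ is either held by $\kappa(\sigma)$ or originates at a face of $\sigma$.

We claim that the cube of every vertex of $M(\sigma)$ has a factor whose two nodes were both created in row $j$. On $Y(\sigma)\times\{4\}$ this is Lemma~\ref{prism}(c). On $M(\sigma')$ it holds by induction. The factor in question is not in the direction chosen for $\sigma$, because in that direction $R(\sigma)$ consisted of one old edge. By Lemma~\ref{prism}(b), the claim therefore holds on $M(\sigma')\times[0,4]$. It follows that every point held by $M(\sigma)$ originates at a face of $\sigma$.

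If $j\ge1$, let $\sigma^-$ be a $d$-cube of $P_{j-1}$ containing $\sigma$. Then $\kappa(\sigma)\subseteq M(\sigma^-)$. So every point held by $Z(\sigma)$ originates at a face of $\sigma$ or of $\sigma^-$. For a given origin, this leaves $O_{d,\rho}(1)$ possible faces $\sigma$. Finally, row $0$ has only $3^d$ faces.
\end{proof}

Processing $\sigma$ marks boundedly many points, and their parents are held by $Z(\sigma)$. By Lemmas~\ref{count} and~\ref{local}, the script is $b$-bounded and marks at most $bn$ points, for some $b=b(d,K)$.

\subsection{The Addresses}

Let $\tau_v$ be a cell with the largest coordinate at $F(z_v,h_v)$. This coordinate is at least $1/(2d+2)=2\eta$. For $i\le m_0$, let the $i$th coordinate of $p_v$ be a centre of the star $Q(\tau_v)_i$. The last $\chi$ trees are still single edges, and we use those coordinates to encode the colour of $v$ in a proper colouring of $G$. Then $p_v$ is a corner of the cube of every vertex of $\tau_v$. In particular, it is marked.

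Let $uv\in E(G)$. By \eqref{short} and \eqref{rho}, the distance between $F(z_u,h_u)$ and $F(z_v,h_v)$ is at most $\eta$. So $\tau_u$ and $\tau_v$ both have positive coordinates at $F(z_v,h_v)$. They are therefore nested and share a vertex $w$. Thus $p_u$ and $p_v$ are corners of $Q(w)$, and they are distinct because their colours differ.

Suppose that $v$ lies in the tile $\sigma\times[j,j+1]$. Then $\tau_v$ belongs to $Z(\sigma)$ or to $Z(\sigma^-)$, so one of these holds $p_v$. By Lemma~\ref{local}, the vertices with a given address lie in boundedly many tiles, and each tile contains boundedly many vertices. After increasing $b$, this proves Lemma~\ref{address}.

\subsection{The Host Graph}

Fix $d,K,k$. By Lemma~\ref{connect}, it is enough to find a host for connected graphs with at most $n$ vertices. Take $m,b$ from Lemma~\ref{address} and $D$ from Theorem~\ref{gr}. Put $\delta:=1/(k(2m+2)^D)$ and take $\lambda$ from Lemma~\ref{realize}. By Theorem~\ref{lps}, there is a $\lambda$-system $(\Gamma;A_1,\dots,A_D)$ with $bn/\lambda\le|\Gamma|=O(n)$ and $|A_i|=O(1)$.

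Let $H_0$ have vertex set $\Gamma\times\{0,1\}^D$. Join $(g,x)$ to $(h,y)$ if $x\ne y$ and $h\in gA_I$, where $I$ is the set of coordinates in which $x$ and $y$ differ. This graph has bounded degree. Each realization $\psi$ of $\{0,1\}^D$ gives a clique $\{(\psi(x),x):x\in\{0,1\}^D\}$ in $H_0$.

Colour $E(H_0)$ with $k$ colours, and apply Theorem~\ref{gr} to each of these cliques. At least a $\delta$ fraction of the realizations yield the same injection $\iota$ and the same colour, say red. Let $I_j$ be the set of coordinates of $\iota$ that equal $x_j$ or $1-x_j$. These sets are non-empty and disjoint. The normalized adjacency operator of $A_{I_j}$ is the product of those of its factors, so $(\Gamma;A_{I_1},\dots,A_{I_m})$ is a $\lambda$-system.

If $\psi$ is uniformly random, then $\psi\circ\iota$ is a uniformly random realization of $\{0,1\}^m$ in this system, by Lemma~\ref{extension} applied at $\iota(0)$. Let $\Omega$ consist of the realizations $\psi'$ of $\{0,1\}^m$ for which $\{(\psi'(x),\iota(x)):x\in\{0,1\}^m\}$ is a red clique. Then $\Omega$ has density at least $\delta$.

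Given $G$, apply Lemma~\ref{realize} to its script. Send $v$ to $(\varphi(p_v),\iota(\pi_v))$, where $\pi_v$ is the parity vector of $p_v$. This is a homomorphism from $G$ to the red graph, and its fibres have size at most $L':=b\prod_i|A_i|=O(1)$. The colour red does not depend on $G$.

Finally, let $H$ be the blow-up of $H_0$ given by Lemma~\ref{blowup} for $L'$. A colouring of $H$ induces a colouring of $H_0$ through the retained vertices. Each of the homomorphisms above then lifts to a monochromatic copy of $G$. We have proved the following.

\begin{thm}\label{host}
For all $d,K,k$ there exists $C$ such that, for every $n$, some graph $H$ with at most $Cn$ vertices and maximum degree at most $C$ has the following property. In every $k$-colouring of $E(H)$, one colour class contains every $n$-vertex graph that has a $(d,K)$-layout.
\end{thm}

\section{Graphs with No Fat Minor}\label{fat}

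Throughout this section, $G$ is an $n$-vertex graph with maximum degree at most $\Delta$, where $\Delta\ge2$, and with no $\ell$-fat $K_t$ minor. By Lemma~\ref{connect}, we may assume that $G$ is connected. Implicit constants depend only on $t,\ell,\Delta$.

For $\omega:V(G)\to[0,\infty)$, put $\|\omega\|^2:=\sum_v\omega(v)^2$. For $u\ne v$, let $\dist_\omega(u,v)$ be the least total weight of a path from $u$ to $v$, \emph{including both ends}. Put $\dist_\omega(u,u):=0$. This distance satisfies the triangle inequality and is a concave function of $\omega$. We write $y_+:=\max\{y,0\}$.

\subsection{Spreading One Set}

A \emph{flow} on $U\subseteq V(G)$ gives a weight $x_P\ge0$ to each path $P$ with distinct ends in $U$, so that each pair of ends receives total weight at most $1$. Its \emph{value} is $|x|:=\sum_Px_P$, and its \emph{congestion} is $c_x(v):=\sum_{P\ni v}x_P$. The next lemma, a form of the crossing lemma, is our only use of the excluded minor.

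\begin{lem}\label{crossing}
There exists $a=a(t,\ell,\Delta)\ge1$ such that, for every flow $x$ on $U$ and every $M\ge1$,
\[
|x|\le aM|U|+a\|c_x\|^2/M^2.
\]
\end{lem}

\begin{proof}
Let $J$ be a simple graph with $V(J)\subseteq V(G)$, and give each edge of $J$ a path in $G$ between its ends. A \emph{crossing} is a pair of disjoint edges of $J$ whose paths are at distance less than $\ell$ in $G$.

Mader's theorem \cite{Mader} says that sufficiently large average degree forces a subdivision of any given graph. So we can choose $a\ge\Delta^\ell$ such that, if $|E(J)|>a|V(J)|$, then $J$ contains a subdivision of $K_t$ in which each edge becomes a path with at least three edges. Given one, let $B_i$ be the union of the paths of its edges at the $i$th branch vertex. Let $P_{ij}$ be a path from $B_i$ to $B_j$ within the union of the paths of the inner edges between branch vertices $i$ and $j$. If $J$ has no crossing, this is an $\ell$-fat $K_t$ minor. By deleting one edge from each crossing, we see that $|E(J)|$ is always at most $a|V(J)|$ plus the number of crossings.

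Now form $V(J)$ by keeping each vertex of $U$ independently with probability $1/M$. Independently for each kept pair, select at most one path between them, choosing $P$ with probability $x_P$. The selected paths define $E(J)$. Taking expectations gives
\[
\frac{|x|}{M^2}\le\frac{a|U|}{M}+\frac1{M^4}\sum_{\dist_G(v,w)<\ell}c_x(v)c_x(w)\le\frac{a|U|}{M}+\frac{\Delta^\ell\|c_x\|^2}{M^4}.\qedhere
\]
\end{proof}

\begin{lem}\label{spread}
For every $U\subseteq V(G)$ and $M\ge1$, there is $g:V(G)\to[0,\infty)$ with $\|g\|^2\le6a^2|U|/M$ such that, for every $u\in U$,
\[
\sum_{v\in U\setminus\{u\}}(1-\dist_g(u,v))_+\le M^2.
\]
\end{lem}

\begin{proof}
The sum of $(1-\dist_g(u,v))_+$ over unordered pairs of distinct vertices in $U$ equals $\max_x(|x|-\langle c_x,g\rangle)$, where $x$ ranges over the compact convex set of flows on $U$. By the minimax theorem and Lemma~\ref{crossing},
\[
\min_{g\ge0}\Bigl(\sum_{\{u,v\}}(1-\dist_g(u,v))_++\frac{M^2}{4a}\|g\|^2\Bigr)
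=\max_x\Bigl(|x|-\frac{a\|c_x\|^2}{M^2}\Bigr)\le aM|U|.
\]
A minimizer has $\|g\|^2\le4a^2|U|/M$, and the desired inequality fails for at most $2a|U|/M$ vertices $u$. Raise $g$ to at least $1$ on those vertices. Their sums become zero, and no other sum increases.
\end{proof}

\subsection{The Radii}

We want, for every $r$, to spread out the vertices of weight at least $r$. Doing so adds weight, which creates more vertices that need to be spread. As with the enlarged rows of \cite{DEGJMM}, the added cost is only a fraction of the original cost. We close the loop with a fixed point.

\begin{lem}\label{weights}
There is $\omega:V(G)\to[1,\infty)$ such that
\begin{enumerate}
\item[(i)] $\omega(u)\le2\Delta\,\omega(v)$ whenever $u$ is adjacent to $v$; and
\item[(ii)] for all $R\ge r>0$, each $\dist_\omega$-ball of radius $R$ contains $O((R/r)^6)$ vertices of weight at least $r$.
\end{enumerate}
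\end{lem}

\begin{proof}
Let $\mathcal K$ be the compact convex set of all $\omega\ge1$ with $\|\omega\|^2\le2n$. For $\omega\in\mathcal K$ and integers $j,s\ge0$, put
\[
\alpha_j(v):=\min\{1,(2^{1-j}\omega(v)-1)_+\},\qquad M_s:=264a^28^s.
\]
Thus $\alpha_j(v)=1$ if $\omega(v)\ge2^j$, and $\alpha_j$ vanishes outside $U_j:=\{v:\omega(v)>2^{j-1}\}$.

Let $\Phi(\omega)$ consist of the $\omega'\in\mathcal K$ such that $\omega'(v)\ge\omega(u)/(2\Delta)$ whenever $u$ is adjacent to $v$, and
\begin{equation}\label{fixed}
\alpha_j(u)\sum_{v\ne u}\alpha_j(v)\Bigl(1-\frac{\dist_{\omega'}(u,v)}{2^{j+s}}\Bigr)_+\le M_s^2\qquad\text{for all }u,j,s.
\end{equation}
These constraints are continuous in $(\omega,\omega')$ and convex in $\omega'$. So $\Phi$ has a closed graph and convex values.

To see that $\Phi(\omega)$ is non-empty, take $g_{j,s}$ from Lemma~\ref{spread} for $U_j$ and $M_s$, and define
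\[
\omega'(v)^2:=1+\sum_{u:\,uv\in E(G)}\frac{\omega(u)^2}{4\Delta^2}+\sum_{j,s\ge0}4^{j+s}g_{j,s}(v)^2.
\]
Then $\omega'\ge2^{j+s}g_{j,s}$, which gives \eqref{fixed}. Since $\sum_j4^j|U_j|\le\frac{16}3\|\omega\|^2\le11n$, we have
\[
\|\omega'\|^2\le n+\frac n2+11n\sum_{s\ge0}\frac{6a^24^s}{M_s}=2n.
\]
Hence $\omega'\in\Phi(\omega)$. By Kakutani's fixed-point theorem, some $\omega$ belongs to $\Phi(\omega)$. It satisfies (i).

For (ii), by rounding and because $\omega\ge1$, it suffices to take $r=2^j$ and $R=2^{j+s}$ with $j,s\ge0$. Let $u$ be one of the vertices being counted. All the others are within distance $2R$ of $u$. Apply \eqref{fixed} with $s+2$ in place of $s$. Each of them contributes at least $1/2$, so there are at most $2M_{s+2}^2=O(2^{6s})$ of them.
\end{proof}

Fix this $\omega$, write $\dist:=\dist_\omega$, and put $r_v:=\sqrt{\omega(v)}$.

\subsection{The Centres}

We sum random functions over all scales, weighted as in Assouad's embedding \cite{Ass}. Each function is a maximum of randomly shifted distances, as in \cite{MPX}.

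Let $i$ range over the non-negative integers for which $2^i$ is at most the diameter. Take independent random variables $\xi_{i,v}\in(0,1]$ with
\[
\Pr(\xi_{i,v}\le y)=\exp\bigl(-(\omega(v)/2^i)^7(y^{-32}-1)\bigr)\qquad(0<y\le1),
\]
and define
\[
\zeta_i(u):=\max_v\bigl(\xi_{i,v}-\dist(u,v)/2^i\bigr).
\]
The function $\zeta_i$ takes values in $(0,1]$ and is $2^{-i}$-Lipschitz. Its value at $u$ depends only on the variables $\xi_{i,v}$ with $\dist(u,v)<2^i$.

\begin{lem}\label{anti}
If $\varepsilon:=\omega(u)/2^i\le1$, then $\zeta_i(u)$ lies in any given interval of length $28\sqrt\varepsilon$ with probability $O(\varepsilon^{1/4})$.
\end{lem}

\begin{proof}
Put $a_v:=(\omega(v)/2^i)^7$ and $\delta_v:=\dist(u,v)/2^i$. All sums below are over the vertices with $\delta_v<1$. These vertices have weight at most $2^i$. Grouping them by weight and using Lemma~\ref{weights}(ii), we get $A:=\sum_va_v=O(\sum_{j\ge0}2^{6j-7j})=O(1)$.

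We have $\Pr(\zeta_i(u)\le y)=e^{-h(y)}$, where $h(y):=\sum_va_v((y+\delta_v)^{-32}-1)_+$. Wherever the derivative exists, $|h'(y)|\le32(h(y)+A)/y$. So $\zeta_i(u)$ has density at most $32(1+A)/y$ at $y$. The part of the interval above $\varepsilon^{1/4}$ therefore has probability $O(\varepsilon^{1/4})$. Finally,
\[
\Pr(\zeta_i(u)\le\varepsilon^{1/4})\le\Pr(\xi_{i,u}\le\varepsilon^{1/4})\le e^{1-1/\varepsilon}\le\varepsilon.\qedhere
\]
\end{proof}

Let the $200$ coordinates of $v\mapsto z_v$ be independent copies of the function $\sum_i2^{i/2}\zeta_i$. For every outcome,
\[
\|z_u-z_v\|_\infty\le\sum_i2^{i/2}\min\{1,\dist(u,v)/2^i\}\le7\sqrt{\dist(u,v)}.
\]
Together with Lemma~\ref{weights}(i), this gives (L1). We obtain (L2) from the local lemma.

A pair $(u,v)$ with $\omega(u)\le\omega(v)$ has \emph{order} $s$ if $2^s\le\dist(u,v)/\omega(u)<2^{s+1}$. Its \emph{scales} are the indices $i$ with $\omega(u)\le2^i\le4^s\omega(u)$. There are at most $2s+1$ of them. Let $s^*$ be a large constant. For each pair of order $s\ge s^*$, let $E_{uv}$ be the event that, in all $200$ coordinates,
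\[
\Bigl|\sum_{i\text{ a scale of }(u,v)}2^{i/2}\bigl(\zeta_i(u)-\zeta_i(v)\bigr)\Bigr|\le14r_u.
\]
The smaller indices contribute at most $4r_u$ to a coordinate of $z_u-z_v$, and the larger indices at most $7r_u$. So if $E_{uv}$ fails, then $\|z_u-z_v\|_\infty>3r_u$.

To bound $\Pr(E_{uv})$, take the scale $i$ with $2^{s-2}\omega(u)<2^i\le2^{s-1}\omega(u)$. The open balls of radius $2^i$ about $u$ and $v$ are disjoint, so $\zeta_i(u)$ is independent of all the other values in the sum. By Lemma~\ref{anti}, one coordinate satisfies the inequality with probability $O(2^{-s/4})$. This is at most $2^{-s/5}$ when $s^*$ is large. Hence
\[
\Pr(E_{uv})\le2^{-40s}.
\]

Suppose that an event $E_{u'v'}$ of order $s'$ shares a variable of scale $i$ with $E_{uv}$. Then $u'$ and $v'$ have weight at least $2^{i-2s'}$. One of them is within distance $2^{i+1}$ of $\{u,v\}$, so both are within distance $2^{i+s'+2}$. By Lemma~\ref{weights}(ii), there are $O(2^{36s'})$ such pairs for each $i$.

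Assign the number $x(E):=2^{-37s}$ to each event $E$ of order $s$. The sum of $x(E')$ over the events that share a variable with $E_{uv}$ is $O(s\sum_{s'\ge s^*}2^{-s'})$, which is at most $s/2$ when $s^*$ is large. Since $1-x\ge4^{-x}$ for $0\le x\le\frac12$,
\[
x(E_{uv})\prod_{E'}(1-x(E'))\ge2^{-38s}\ge\Pr(E_{uv}).
\]
By the asymmetric Lov\'asz local lemma, there is an outcome in which none of these events occurs.

Fix such an outcome, and consider the vertices counted in (L2) for some $z$ and $r$. Let $u$ have the least weight among them. Every other such vertex $v$ has $\|z_u-z_v\|_\infty\le2r\le2r_u$, and therefore $\dist(u,v)<2^{s^*}\omega(u)$. By Lemma~\ref{weights}(ii), there are $O(1)$ of them. This establishes (L2) and proves Theorem~\ref{layout}.

Theorems~\ref{layout} and~\ref{host} together give Theorem~\ref{main-all}, and hence Theorem~\ref{main}.

\section{Conclusion}\label{conclusion}

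A layout of $G$ is also a layout of any fixed power of $G$, with a larger value of $K$. So Theorem~\ref{host} applies to all subgraphs of fixed powers of the graphs in Theorem~\ref{main-all}. By replacing crossings with vertices, this covers bounded-degree graphs drawn on a fixed surface with a bounded number of crossings per edge. Three questions remain.

\begin{enumerate}
\item Our constants are enormous, in part because of the Graham--Rothschild theorem. For fixed $t$ and $k$, can the constant in Theorem~\ref{main} be made polynomial in $\Delta$?
\item The labelling scheme of \cite{DEGJMM} handles all subgraphs of the strong product of a bounded-treewidth graph and a path. Our argument does not. Do the bounded-degree graphs of this kind have linear size-Ramsey numbers?
\item We did not optimize the dimension in Theorem~\ref{layout}. Can $200$ be replaced by $2$?
\end{enumerate}

\end{document}
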